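\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\aaa}{{\mathfrak a}}
\newcommand{\bbb}{{\mathfrak b}}
\newcommand{\ddd}{{\mathfrak d}}
\newcommand{\hhh}{{\mathfrak h}}
\newcommand{\mmm}{{\mathfrak m}}
\newcommand{\nnn}{{\mathfrak n}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
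\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Hodge cycles in Milnor lattices]
{Hodge cycles in Milnor lattices and Torelli type conjectures:
a sharp inequality in four variables and its failure in six}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
An isomorphism of Brieskorn lattices is a special case of a Hodge cycle
in a Milnor lattice. Hertling's Torelli conjecture for unmarked
singularities would follow from an inequality for these cycles: the
locus in the universal unfolding where a cycle stays Hodge has
codimension at most the absolute value of the Seifert form on the cycle.
We determine the numbers of variables in which this holds for all Hodge
cycles. It holds for every singularity in four variables, and the
tangent space of the locus attains the bound exactly for determinantal
cycles. It fails in every even number of variables from six on, by a
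factor which grows exponentially. The Torelli conjecture in general
remains open.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{c1}

\noindent
This paper starts from the work \cite{GH1} of Gau{\ss} and Hertling.
By a singularity we mean a holomorphic germ $f:(\C^{n+1},0)\to(\C,0)$
with an isolated critical point. It has a Milnor lattice $Ml(f)$ of
rank $\mu$, a Seifert form $L$ and a Brieskorn lattice $H_0''(f)$.

\begin{conjecture}\label{t1.1}
\textup{(Hertling \cite{He1}, see \cite[conjecture 5.11 (b)]{GH1})}
Within one $\mu$-homotopy class, the triple $(Ml(f),L,H_0''(f))$
determines $f$ up to right equivalence.
\end{conjecture}

A stronger version asks that the period map $BL$ for marked
singularities be injective. Both versions hold for modality $\leq2$
\cite{He1,He3,GH1,GH2}. The proofs calculate the period map and the
group $G_\Z=\Aut(Ml(f),L)$ family by family. Here we look for a general
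reason for the conjecture.

Let $f$ have $2m$ variables. We call a monodromy invariant cycle
$\gamma\in Ml(f)$ a {\it Hodge cycle} if all its periods
$\int_{\gamma(t)}\omega/df$ are divisible by $t^{m-1}$. The parameters
of a universal unfolding where this persists form its {\it Hodge locus}.
Let $c(\gamma)$ be the codimension of this locus and $a(\gamma)$ the
codimension of its Zariski tangent space. We compare these analytic
invariants with the topological invariant
$q(\gamma):=|L(\gamma,\gamma)|$.

An isomorphism between the triples of two singularities $f$ and $g$
gives a Hodge cycle $\gamma$ of $g(x)-f(y)$. If it satisfies
$a(\gamma)\leq q(\gamma)$, then $f$ and $g$ are right equivalent
(theorem \ref{t5.1}). So one may ask whether all Hodge cycles satisfy
this inequality. Our main result answers this in every dimension.

\begin{theorem}\label{t1.2}
(a) Every Hodge cycle $\gamma$ of every singularity $f$ in four
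variables satisfies
$$a(\gamma)\leq c(\gamma)\leq q(\gamma).$$
One has $a(\gamma)=q(\gamma)$ if and only if $\gamma$ is the class of
the cokernel of a square matrix of holomorphic germs with
determinant $f$.

(b) For every $m\geq3$, some singularity in $2m$ variables has a Hodge
cycle with
$$c(\gamma)\geq a(\gamma)\geq
\Bigl(\frac{51}{50}\Bigr)^{\lfloor m/3\rfloor}\cdot q(\gamma)>0.$$
For $m=3$ one can take $g(x)+g(y)$ with $g$ a ternary quartic.
\end{theorem}

Part (a) implies that in corank 3 and 4 no reflection in $G_\Z$ fixes
a Brieskorn lattice (corollary \ref{t5.3}). Its special case
$g(x)-f(y)$ gives conjecture \ref{t1.1} in two variables. We do not
settle the conjecture in more variables. The cycles in part (b) give no
counterexample to it, but they show that it is not an instance of an
inequality $a\leq q$ valid for all Hodge cycles.

For homogeneous $f$, the number $a(\gamma)$ is the length of the
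Gorenstein algebra of a Hodge class, which Voisin \cite{Vo} and
Otwinowska \cite{Ot} used to bound codimensions of Noether-Lefschetz
loci from below. Upper bounds in terms of the self-intersection are
predicted, for Calabi-Yau fourfolds, by the tadpole conjecture
\cite{BBGL}, see also \cite{FL}. The earlier work closest to part (a)
concerns Hochster's theta pairing \cite{BvS,Da,DK,MPSW}. We use the
index theorem of Buchweitz and van Straten, and Dao's idea of
exploiting the vanishing of $\Ext^1$ for reflexive modules of rank one.
What is new in part (a) is the comparison with Hodge loci and the
equality case. Viewing cycles of $g(x)-f(y)$ as correspondences is
standard for matrix factorizations \cite{CR}. Huybrechts and Rennemo
\cite{HR} passed from Hodge isometries to Jacobi algebras for cubic
fourfolds.

Section \ref{c2} reviews periods and the theta pairing, and section
\ref{c3} introduces Hodge cycles. Part (a) is proved in section
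\ref{c4} and applied to Torelli type questions in section \ref{c5}.
Part (b) is proved in section \ref{c6}.

\section{Review on periods and on the theta pairing}\label{c2}

\noindent
References for the facts on periods are \cite{AGV,He2,Lo}.
Let $(\OO,\mmm)$ be the local ring of $(\C^{n+1},0)$ and $\Omega^k$ the
module of germs of $k$-forms. Let $J_f$ be the Jacobi ideal and
$Q_f=\OO/J_f$. For $\gamma\in Ml(f)\otimes\C$ and
$\omega\in\Omega^{n+1}$ put
$$P_\gamma(\omega)(t):=\int_{\gamma(t)}\omega/df .$$
A cycle is determined by its periods, and so is an element of
$H_0''(f)=\Omega^{n+1}/df\wedge d\Omega^{n-1}$. Multiplication by $t$
and integration from $0$ to $t$ act on $H_0''(f)$. The cokernel of the
integration is $\Omega_f:=\Omega^{n+1}/df\wedge\Omega^n$. It is a free
$Q_f$-module of rank one, with a nondegenerate residue pairing $\Res_f$.

For singularities $f$ and $g$ in disjoint sets of variables one has
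$Ml(f+g)=Ml(f)\otimes Ml(g)$. The monodromy, and up to a sign the
Seifert form, are the tensor products, and
\begin{equation}\label{2.1}
P_{\gamma\otimes\gamma'}(\omega\wedge\omega')(t)
=\pm\int_0^tP_\gamma(\omega)(u)\,P_{\gamma'}(\omega')(t-u)\,du .
\end{equation}
The signs depend only on the numbers of variables.

Let $B$ be a small open ball around $0$. Put
$U:=f^{-1}(0)\cap B-\{0\}$, and let $K\subset\partial B$ be the link.
The monodromy invariant cycles form the radical $\Rad(I)$ of the
intersection form. It is the image of $H_n(K,\Z)$, and for $n\geq3$
\begin{equation}\label{2.2}
\Rad(I)=H_n(K,\Z)=H^{n-1}(K,\Z)=H^{n-1}(U,\Z).
\end{equation}
On $\Rad(I)$ the form $L$ is, up to a sign, the linking number in
$\partial B$, where one cycle is pushed into a nearby fiber of $f$.

A cycle $\gamma\in\Rad(I)$ can be realized near $\partial B$ for all
small $t$, including $t=0$. So its periods are holomorphic,
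$P_\gamma(\omega)=\sum_{k\geq0}p_k(\omega)t^k$. With the tube
$\Gamma:=\bigcup_{|t|=\eta}\gamma(t)$ one has
\begin{equation}\label{2.3}
p_k(\omega)=\frac1{2\pi i}\int_\Gamma\frac{\omega}{f^{k+1}}.
\end{equation}
The formula $P_\gamma(df\wedge\zeta)=\int_0^tP_\gamma(d\zeta)$ gives
\begin{equation}\label{2.4}
p_0(df\wedge\zeta)=0,\qquad
k\,p_k(df\wedge\zeta)=p_{k-1}(d\zeta)\quad(k\geq1).
\end{equation}
By induction, each $p_k$ vanishes on $\mmm^r\Omega^{n+1}$ for large
$r$. Thus $p_k$ is determined by its values on polynomial forms.

Now let $n=3$ and $R:=\OO/(f)$, a normal domain of depth 3. A finitely
generated $R$-module $N$ has a first Chern class in $H^2(U,\Z)$. We call
the corresponding cycle $[N]\in\Rad(I)$ its {\it class}. For $k\gg0$ put
\begin{align*}
\theta(N,N')&:=\dim\Tor^R_{2k}(N,N')-\dim\Tor^R_{2k+1}(N,N'),\\
\chi(N,N')&:=\dim\Ext_R^{2k}(N,N')-\dim\Ext_R^{2k+1}(N,N').
\end{align*}

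\begin{theorem}\label{t2.1}\cite[Main Theorem]{BvS}
$\theta(N,N')=\pm L([N],[N'])$.
\end{theorem}

If $N$ is maximal Cohen-Macaulay, then $\chi(N,N')=\pm\theta(N^*,N')$
\cite[section 1]{BvS}. Passing to a syzygy changes $\chi$ and the class
only by a sign. Hence for every $N$
\begin{equation}\label{2.5}
|\chi(N,N)|=|L([N],[N])|.
\end{equation}

\section{Hodge cycles and their Hodge loci}\label{c3}

\noindent
In this section $f$ is a singularity in $n+1=2m$ variables.

\begin{definition}\label{t3.1}
(a) A cycle $\gamma\in\Rad(I)$ is a {\it Hodge cycle} if $p_k=0$ for all
$k<m-1$. Then we put $\ell_\gamma:=p_{m-1}$ and
\begin{gather*}
\aaa_\gamma:=\{h\in\OO\,|\,\ell_\gamma(h\,\Omega^{2m})=0\},\qquad
A_\gamma:=\OO/\aaa_\gamma,\\
a(\gamma):=\dim A_\gamma,\qquad q(\gamma):=|L(\gamma,\gamma)|.
\end{gather*}

(b) Let $m\geq2$. Let $F_s=f+\sum s_ih_i$, where $h_1,\dots,h_\mu$
represent a basis of $Q_f$. The {\it Hodge locus} of a Hodge cycle
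$\gamma$ is the germ in $(\C^\mu,0)$ whose ideal $\hhh_\gamma$ is
generated by the functions
\begin{equation}\label{3.1}
s\mapsto\int_\Gamma\frac{\omega}{F_s^{m-1}},\qquad
\omega\textup{ a polynomial }2m\textup{-form}.
\end{equation}
Its codimension is $c(\gamma)$.
\end{definition}

By \eqref{2.3} and \eqref{2.4}, $\aaa_\gamma$ contains $f$ and $J_f$.
The function \eqref{3.1} vanishes at $0$, and its linear part is
$2\pi i(1-m)\sum s_i\,\ell_\gamma(h_i\omega)$. So the Zariski tangent
space of the Hodge locus is $\aaa_\gamma/J_f$, and
\begin{equation}\label{3.2}
a(\gamma)\leq c(\gamma).
\end{equation}

\begin{lemma}\label{t3.2}
Suppose $f=\sum_{i=1}^mu_iv_i$ with $u_i,v_i\in\mmm$. Then the link of
$\{u=0\}$, counted with multiplicities, is a Hodge cycle $\gamma$. The
functional $\ell_\gamma$ is a nonzero multiple of the Grothendieck
residue with denominators $(u,v)$, and
$a(\gamma)=q(\gamma)=\dim\OO/(u,v)$.
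\end{lemma}

{\bf Proof:}
First let $(u,v)$ be coordinates. Then $\mu=1$. The links of $\{u=0\}$
and $\{v=0\}$ have linking number $\pm1$, so both are up to a sign the
vanishing cycle $\delta$. One has
$P_\delta(\phi\,du\wedge dv)=C\phi(0)t^{m-1}+O(t^m)$ with $C\neq0$.

In general the map $\pi=(u,v)$ is finite, because $J_f\subset(u,v)$.
The preimage of a small ball can be used in place of $B$
\cite[chapter 2]{Lo}. The cycle $\gamma$ is the pull-back of $\delta$,
so $P_\gamma(\omega)=P_\delta(\pi_*\omega)$. The trace $\pi_*\omega$ is
holomorphic, and its value at $0$ is the Grothendieck residue of
$\omega$. Local duality gives $\aaa_\gamma=(u,v)$. Finally, $\pm\gamma$
is also the link of $\{v=0\}$. So $q(\gamma)$ is the intersection
multiplicity of the complete intersections $\{u=0\}$ and $\{v=0\}$,
which is $\dim\OO/(u,v)$.
\hfill$\Box$

\begin{lemma}\label{t3.3}
Let $g$ be a singularity in $2m'$ other variables.

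(a) If $\gamma_i$ and $\gamma_i'$ are Hodge cycles of $f$ and $g$, then
$\gamma=\sum\gamma_i\otimes\gamma_i'$ is a Hodge cycle of $f+g$, and
$\ell_\gamma=C\sum\ell_{\gamma_i}\otimes\ell_{\gamma_i'}$. Here $C\neq0$
depends only on $m$ and $m'$. On products of two Hodge cycles, $a$ and
$q$ are multiplicative.

(b) If $g=w^2+w'^2$ and $Ml(g)=\Z\delta$, then
$\gamma\mapsto\gamma\otimes\delta$ is a bijection between the Hodge
cycles of $f$ and those of $f+g$. It preserves $a$ and $q$.
\end{lemma}

{\bf Proof:}
It suffices to test forms $\omega\wedge\omega'$. The convolution of
$t^k$ and $t^l$ is a positive multiple of $t^{k+l+1}$, so \eqref{2.1}
gives (a). In (b), $\delta$ is invariant, $a(\delta)=q(\delta)=1$, and
$P_\delta(dw\wedge dw')$ is a nonzero constant. So by \eqref{2.1},
$\gamma$ is a Hodge cycle whenever $\gamma\otimes\delta$ is one.
\hfill$\Box$

\section{The inequality for singularities in four variables}\label{c4}

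\noindent
Here $f$ has four variables and $R=\OO/(f)$. The next theorem contains
theorem \ref{t1.2} (a).

\begin{theorem}\label{t4.1}
Let $\gamma$ be a Hodge cycle of $f$.

(a) There is a reflexive $R$-module $N$ of rank one with $[N]=\gamma$.
It satisfies $q(\gamma)=\dim\Ext^2_R(N,N)$.

(b) $c(\gamma)\leq q(\gamma)$.

(c) $q(\gamma)\geq a(\gamma)+\dim\Ext^2_\OO(N,N)$.

(d) $a(\gamma)=q(\gamma)$ if and only if $N$ is the cokernel of a square
matrix $\Phi$ over $\OO$ with $\det\Phi=f$. In that case $\aaa_\gamma$
is generated by the submaximal minors of $\Phi$, and the Hodge locus is
smooth of codimension $q(\gamma)$.
\end{theorem}

The proof uses a version of the Lefschetz theorem on $(1,1)$-classes
with parameters. Let $\Lambda$ be a finite dimensional local
$\C$-algebra, and let $F\in\OO(B)\otimes\Lambda$ reduce to $f$. Denote by
$U_\Lambda$ the complex space $(U,(\OO_B\otimes\Lambda)/(F))$.

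\begin{lemma}\label{t4.2}
A class $\gamma\in\Rad(I)=H^2(U,\Z)$ is the Chern class of a line bundle
on $U_\Lambda$ if and only if $\int_\Gamma\omega/F=0$ in $\Lambda$ for
all polynomial $4$-forms $\omega$. Furthermore $H^1(U_\Lambda,\OO)=0$,
so the line bundle is unique.
\end{lemma}

{\bf Proof:}
Put $B^*=B-\{0\}$. Then $H^1(B^*,\OO)=H^2(B^*,\OO)=0$, and
$H^3(B^*,\OO)$ consists of Laurent series in which all exponents are
negative. The coefficients of a Dolbeault class $\xi$ are, up to a
constant, the integrals $\int_\Sigma\xi\wedge\omega$, where $\omega$ is
a monomial form and $\Sigma\subset B$ is a sphere around $0$.
Multiplication by $F$ gives $H^1(U_\Lambda,\OO)=0$ and an injection
$$H^2(U_\Lambda,\OO)\hookrightarrow H^3(B^*,\OO)\otimes\Lambda.$$
By the exponential sequence, $\gamma$ is a Chern class if and only if
its image $\xi$ in the last group vanishes.

Choose a tubular neighborhood $W$ of $U$ in $B^*$ and a closed $2$-form
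$\phi$ on $W$ representing $\gamma$. Choose a smooth function $\kappa$
on $B^*$ with support in $W$ which equals $1$ near $U$. The function $F$
acts injectively on the Dolbeault complex with coefficients in
$\Lambda$, so the cokernel is a fine resolution of $\OO_{U_\Lambda}$.
There $\gamma$ is represented by $\phi^{0,2}$, which lifts to
$\kappa\phi^{0,2}$. Thus $\xi=F^{-1}\bar\partial\kappa\wedge\phi^{0,2}$.

The form $\phi\wedge\omega/F$ is closed on $W-U$. For small $\eta$,
Stokes' theorem gives
$$\int_\Sigma\xi\wedge\omega
=\int_\Sigma d\kappa\wedge\phi\wedge\frac\omega F
=\pm\int_{\Sigma\cap\{|f|=\eta\}}\phi\wedge\frac\omega F
=\pm\int_\Gamma\frac\omega F .$$
In the last step, $\Sigma\cap\{|f|=\eta\}\cong K\times S^1$, and $\phi$
is Poincar\'e dual to $\gamma\times S^1=\Gamma$.
\hfill$\Box$

\bigskip
By \eqref{2.3}, the condition in the lemma does not change when $B$ is
shrunk.

\medskip
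{\bf Proof of theorem \ref{t4.1}:}
(a) Lemma \ref{t4.2} with $\Lambda=\C$ gives a unique line bundle $\LL$
on $U$ with class $\gamma$. As a coherent sheaf on $B^*$ it has depth 3
along its support. By the extension theorem of Trautmann \cite{Tr}, its
direct image under $j:B^*\hookrightarrow B$ is coherent. The stalk
$N:=(j_*\LL)_0$ is reflexive of rank one, and $\Hom_R(N,N)=R$.

As in \cite{Da}, $\Ext^1_R(N,N)=0$. Indeed, an extension of $N$ by $N$
splits on $U$ because $H^1(U,\OO)=0$, and the splitting extends because
all three modules have depth $\geq2$.

Write $E^i_R$ and $E^i_\OO$ for $\Ext^i(N,N)$ over the two rings. They
are related by the change of rings sequence
$$\dots\to E^i_R\to E^i_\OO\to E^{i-1}_R\to E^{i+1}_R\to E^{i+1}_\OO
\to\dots$$
As $N$ has depth $\geq2$, $E^i_\OO=0$ for $i\geq3$. So $E^1_R=0$ implies
that all odd $E^i_R$ vanish, and $E^2_R\cong E^4_R\cong\dots$. Now
\eqref{2.5} shows $q(\gamma)=\dim E^2_R$.

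\medskip
(b) Let $S=\C[[s_1,\dots,s_\mu]]$, with maximal ideal $\nnn$. For a
local $S$-algebra $\Lambda$ of finite dimension over $\C$, consider the
$\Lambda$-flat modules over $(\OO\otimes\Lambda)/(F_s)$ which reduce to
$N$. This deformation functor has tangent space $E^1_R=0$. The
obstruction to lifting along a small extension with kernel $V$ lies in
$E^2_R\otimes V$ and is functorial in $V$ \cite[IV.3.1]{Il}. By
\cite{Schl} the functor has a hull $S/\ddd$. So $N$ deforms over
$\Lambda$ if and only if $\ddd\Lambda=0$.

Choose $r$ with $\ddd\cap\nnn^r\subset\nnn\ddd$. The small extension
$$S/(\nnn\ddd+\nnn^r)\to S/(\ddd+\nnn^r)$$
has kernel $V=\ddd/\nnn\ddd$. If $\dim V>\dim E^2_R$, the obstruction
would vanish on a nonzero quotient of $V$. Then $N$ would deform over an
algebra in which $\ddd$ is not zero. Hence $\ddd$ is generated by at
most $q(\gamma)$ elements.

A deformation of $N$ over $\Lambda$ restricts to a line bundle on
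$U_\Lambda$, after shrinking $B$. Lemma \ref{t4.2} therefore shows
$\hhh_\gamma\subset\ddd+\nnn^k$ for all $k$, that is,
$\hhh_\gamma S\subset\ddd$. Krull's height theorem gives
$c(\gamma)\leq q(\gamma)$.

\medskip
(c) The change of rings sequence starts with
$$0\to E^1_\OO\to R\to E^2_R\to E^2_\OO\to0 .$$
Let $\bbb\subset\OO$ be the preimage of the image of $E^1_\OO$. Then
\begin{equation}\label{4.1}
q(\gamma)=\dim\OO/\bbb+\dim E^2_\OO .
\end{equation}
On an extension $0\to N\to N'\to N\to0$ of $\OO$-modules, let
$\varepsilon$ be the composition $N'\to N\to N'$. The map
$E^1_\OO\to R$ sends $N'$, up to a sign, to the element $h$ with
$f=\varepsilon h$ on $N'$. So $h\in\bbb$ if and only if $N$ deforms
along $F=f-\varepsilon h$ over
$\Lambda=\C[\varepsilon]/(\varepsilon^2)$. For this $F$,
$$\frac1{2\pi i}\int_\Gamma\frac\omega F
=\varepsilon\,\ell_\gamma(h\omega).$$
By lemma \ref{t4.2}, $h\in\aaa_\gamma$ if and only if $\LL$ extends to
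$U_\Lambda$. Thus $\bbb\subset\aaa_\gamma$, and \eqref{4.1} gives (c).

\medskip
(d) Suppose that $N$ has depth 2. Then it has projective dimension 2
over $\OO$, so it is not the cokernel of a matrix $\Phi$ as stated. Also
\begin{equation}\label{4.2}
E^2_\OO=\Ext^2_\OO(N,\OO)\otimes N\neq0,
\end{equation}
so $a(\gamma)<q(\gamma)$ by (c).

Suppose that $N$ has depth 3. Then it is the cokernel of an injective
square matrix $\Phi$. As $N$ has rank one over $R$, we can arrange
$\det\Phi=f$. Now $E^2_\OO=0$ and $R^1j_*\LL=0$. If $\LL$ extends to a
line bundle $\LL'$ on $U_\Lambda$, then $(j_*\LL')_0$ is therefore an
extension of $N$ by $N$. So $\bbb=\aaa_\gamma$, and \eqref{4.1} gives
$a(\gamma)=q(\gamma)$.

The extensions of $N$ by $N$ are the cokernels of the matrices
$\Phi+\varepsilon\Psi$. The linear terms of their determinants form the
ideal of submaximal minors, so this ideal is $\bbb$. By (b) and
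\eqref{3.2}, $a(\gamma)=c(\gamma)$, so the Hodge locus is smooth.
\hfill$\Box$

\begin{example}\label{t4.3}
Let $f$ define a smooth surface of degree $d$ in $\P^3$, with plane
section $H$. A divisor $D$ on it gives a Hodge cycle $\gamma$ with
$q(\gamma)=(D\cdot H)^2-d\,D^2$ \cite{BvS,MPSW}. If $\gamma\neq0$, then
$A_\gamma$ is the Gorenstein algebra of socle degree $2d-4$ from
Noether-Lefschetz theory. Theorem \ref{t4.1} says
$$\dim A_\gamma\leq(D\cdot H)^2-d\,D^2,$$
with equality if and only if $H^1(\OO(D+kH))=0$ for all $k\in\Z$. For a
line both sides are $(d-1)^2$.
\end{example}

\section{Hodge cycles and Torelli type questions}\label{c5}

\noindent
An isomorphism $\psi:(Ml(f),L)\to(Ml(g),L)$ {\it respects the Brieskorn
lattices} if there is a bijection $\psi^*:H_0''(g)\to H_0''(f)$ with
$P_{\psi\gamma}(\omega)=P_\gamma(\psi^*\omega)$ for all $\gamma$ and
$\omega$.

\begin{theorem}\label{t5.1}
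Let $f$ and $g$ be singularities in $m$ variables, and let $\psi$ be
such an isomorphism. It defines a Hodge cycle $\gamma_\psi$ of
$g(x)-f(y)$ with
$$q(\gamma_\psi)=\mu\leq a(\gamma_\psi).$$
Equality holds if $\pm\psi$ comes from a coordinate change. If equality
holds, then $f$ and $g$ are right equivalent.
\end{theorem}

{\bf Proof:}
Write $f(x)-f(y)=\sum(x_i-y_i)v_i(x,y)$, so that
$v_i(x,x)=\partial f/\partial x_i$. By lemma \ref{t3.2}, the diagonal
gives a Hodge cycle $\Delta\in Ml(f)\otimes Ml(-f)$ with
$q(\Delta)=\mu$ and
$\ell_\Delta(\omega\wedge\omega')=C\Res_f(\omega,\omega')$, where
$C\neq0$. Put $\gamma_\psi:=(\psi\otimes\id)(\Delta)$. It is monodromy
invariant, and $q(\gamma_\psi)=\mu$.

The map $\psi^*$ commutes with $t$ and with integration. So it induces
an isomorphism $\Psi:\Omega_g\to\Omega_f$ with $\Psi\circ g=f\circ\Psi$.
By \eqref{2.1}, $\gamma_\psi$ is a Hodge cycle, and
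$$\ell_{\gamma_\psi}(\omega\wedge\omega')=C\Res_f(\Psi\omega,\omega').$$
Hence $A_{\gamma_\psi}$ is isomorphic to the bimodule
$Q_f\Psi Q_g\subset\Hom_\C(\Omega_g,\Omega_f)$ generated by $\Psi$. This
contains $Q_f\Psi$ and $\Psi Q_g$, which both have dimension $\mu$. So
$a(\gamma_\psi)\geq\mu$, with equality if and only if
$\Psi Q_g\Psi^{-1}=Q_f$. A coordinate change has this property.

In the case of equality we obtain an algebra isomorphism $Q_g\to Q_f$
which maps $[g]$ to $[f]$. This implies right equivalence by a theorem
of Scherk \cite{Sche}, whose proof we recall. Lift the isomorphism to a
coordinate change. Then $J_f=J_g=:J$ and $g-f\in J$. By Nakayama's
lemma, $f_s=f+s(g-f)$ has Jacobi ideal $J$ for all $s$ outside a finite
subset of $\C-\{0,1\}$. Near each such $s$ we can write
$g-f=\sum\xi_i(x,s)\,\partial f_s/\partial x_i$. The flow of
$\partial_s-\sum\xi_i\partial_{x_i}$ preserves the function $f_s(x)$,
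hence also its relative critical locus $\{x=0\}$. So all these $f_s$ are
right equivalent.
\hfill$\Box$

\begin{remark}\label{t5.2}
For $m=2$, theorem \ref{t4.1} forces equality. So conjecture \ref{t1.1}
for plane curves is the special case of the inequality for the cycles
$\gamma_\psi$.
\end{remark}

In corank 3 and 4, theorem \ref{t4.1} applies to $f$ itself. It excludes
the simplest way in which $BL$ could fail to be injective. By a
{\it reflection} we mean an element $\sigma\in G_\Z$ of order 2 such
that $\sigma-\id$ has rank one.

\begin{corollary}\label{t5.3}
If $f$ has corank 3 or 4, then no reflection respects its Brieskorn
lattice.
\end{corollary}

{\bf Proof:}
Stabilization changes neither $G_\Z$ nor the stabilizer of the Brieskorn
lattice, so let $f$ have four variables. Suppose that $\sigma$ is a
reflection which respects $H_0''(f)$. Let $\gamma$ generate its
$(-1)$-eigenlattice. The two eigenspaces are left and right orthogonal
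for $L$. So $L(\gamma,\gamma)\neq0$ and
$\sigma(b)=b-2L(b,\gamma)L(\gamma,\gamma)^{-1}\gamma$. As $L$ is
unimodular, $|L(\gamma,\gamma)|\leq2$. The monodromy $M_h$ commutes with
$\sigma$, and $L(M_h\gamma,\gamma)=L(\gamma,\gamma)$. Hence
$M_h\gamma=\gamma$.

The reflection splits $H_0''(f)$ and Steenbrink's mixed Hodge structure.
The summand of rank one has trivial monodromy, so it has weight 4 and
type $(2,2)$. By Varchenko's description of the Hodge filtration
\cite[chapter 10]{He2}, the corresponding summand of $H_0''(f)$ is
generated by $t$ times a flat section. Thus $\gamma$ is a Hodge cycle
with $a(\gamma)\geq1$.

The module $N$ is not free, so it needs at least two generators. If it
had depth 2, then \eqref{4.2} and theorem \ref{t4.1} (c) would give
$q(\gamma)\geq3$. So $f=\det\Phi$, where $\Phi$ has size $\geq2$ and
entries in $\mmm$, and its submaximal minors generate an ideal of
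colength $\leq2$. Then $\Phi$ has size 2, and three of its entries are
part of a coordinate system. So $f=\pm x_1x_2+x_3h$, which has corank
$\leq2$. This is a contradiction.
\hfill$\Box$

\section{Failure of the inequality in six and more variables}\label{c6}

\begin{theorem}\label{t6.1}
There are a smooth ternary quartic $g$ and a Hodge cycle $\gamma$ of
$g(x)+g(y)$ with $q(\gamma)=100$ and $a(\gamma)\geq102$.
\end{theorem}

Theorem \ref{t1.2} (b) follows by taking tensor powers and adding
squares, see lemma \ref{t3.3} and \eqref{3.2}.

\medskip
{\bf Proof:}
Put $f=w^2+g(x)$. By lemma \ref{t3.3} (b), it suffices to find the cycle
for the sum of two copies of $f$.

\medskip
{\bf The lattice.}
The surface $Z=\{f=0\}\subset\P(1,1,1,2)$ is a del Pezzo surface of
degree 2, see \cite[chapter 8]{Do}. Let $H$ be its anticanonical class
and $(\,,)$ the negative of the intersection form. Then $H^\perp$ is
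the root lattice $E_7$. The link is a circle bundle over $Z$, so by
\eqref{2.2} and orthogonal projection
$$\Rad(I)=H^2(Z,\Z)/\Z H=E_7^*.$$
The monodromy group of the family of smooth quartics acts on this
lattice as the Weyl group, and it preserves $L$. So $L$ is a multiple
of $(\,,)$.

A bitangent $l$ gives $f=(w-r)(w+r)+lk$ with $\deg r=2$ and $\deg k=3$.
The $(-1)$-curve $\{l=w-r=0\}$ has norm $3/2$ in $E_7^*$, and lemma
\ref{t3.2} gives it $q=6$. Therefore
\begin{equation}\label{6.1}
L=\pm4\,(\,,)\quad\textup{on }E_7^*.
\end{equation}

If $h$ has weighted degree $i$, the periods of $h\,dx\wedge dw$ are
multiples of $t^{(i+1)/4}$. So every $\delta\in E_7^*$ is a Hodge cycle,
and $\ell_\delta$ is a functional on $(Q_g)_3$. The graded pieces of
$Q_g=Q_f$ have dimensions $1,3,6,7,6,3,1$. A homogeneous basis of $Q_g$
generates $H_0''(f)$ over $\C\{t\}$, and only in degree 3 is the
exponent $(i+1)/4$ an integer. Hence $\delta\mapsto\ell_\delta$ is
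injective on $E_7\otimes\C$, and it gives an isomorphism
\begin{equation}\label{6.2}
E_7\otimes\C\cong(Q_g)_3^* .
\end{equation}

\medskip
{\bf The cycle.}
Let $l_1,\dots,l_4$ be lines in general position. Let $z_1,\dots,z_4$
be the points $l_i\cap l_j$ with $i\in\{1,2\}$ and $j\in\{3,4\}$, and
let $z_5=l_1\cap l_2$ and $z_6=l_3\cap l_4$. Take
$$g=l_1l_2l_3l_4-\epsilon g_1,$$
where the quartic $g_1$ vanishes at no $z_i$ and $\epsilon>0$ is small.
For $\epsilon=0$ the surface $Z$ has six nodes. Their vanishing cycles
$\delta_1,\dots,\delta_6$ are orthogonal roots. Up to signs they are the
exceptional curves of the resolved nodal surface.

On that surface, the divisor of $l_1/l_2$ is congruent modulo 2 to
$\delta_1+\dots+\delta_4$. So
$$\rho:=\tfrac12(\delta_1+\delta_2+\delta_3+\delta_4)\in E_7 .$$
These roots span a lattice $D_4$. Its orthogonal complement in $E_7$ has
type $3A_1$, and is spanned by $\delta_5,\delta_6$ and one more root
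$\delta_7$. For $b\in E_7$,
$$\sum_{i=1}^7(b,\delta_i)\equiv\sum_{i=1}^7(b,\delta_i)^2=2(b,b)
\equiv0\mod2 .$$
Hence $e:=\frac12(\delta_5+\delta_6+\delta_7)\in E_7^*$. So the bilinear
form
$$T(b,b'):=(b,b')-(b,\rho)(\rho,b')-(b,e)(e,b')$$
is integral on $E_7$. It is therefore an element
$\gamma\in E_7^*\otimes E_7^*$, and a Hodge cycle by lemma \ref{t3.3}.

The matrix $T_{ij}=T(\delta_i,\delta_j)$ is block diagonal with blocks
of sizes 4 and 3. Both blocks have diagonal entries $1$ and all other
entries $-1$, and both are invertible. We have
$\gamma=\frac14\sum T_{ij}\,\delta_i\otimes\delta_j$, so \eqref{6.1}
gives
$$q(\gamma)=4\sum T_{ij}^2=4\cdot25=100 .$$

\medskip
{\bf The limit of the periods.}
Integration over the fibers of the circle bundle gives, for a cubic
form $h(x)$,
$$\ell_\delta(h)=C\int_{\textup{tube}(\delta)}\frac{h\,\Omega}{f^2}.$$
Here $\Omega$ is the contraction of $dx\wedge dw$ with the Euler field,
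and $C\neq0$ does not depend on $\epsilon$.

Near the $i$-th node, the Morse lemma gives coordinates $u_1,u_2,u_3$ in
which the integrand is $\phi(u)\,du/(\sum u_k^2-\epsilon)^2$. The
function $\phi$ does not depend on $\epsilon$, and $\phi(0)$ is a fixed
nonzero multiple of $h(z_i)$. Up to a constant, the integral over the
tube of $\delta_i$ is
$$\frac d{d\epsilon}\int_{\delta_i}\frac{\phi\,du}{d\sum u_k^2}
=\pi\phi(0)\,\epsilon^{-1/2}+O(\epsilon^{1/2}).$$
The class $\delta_7$ is orthogonal to $\delta_1,\dots,\delta_6$. So it
is represented by a cycle away from the nodes, and $\ell_{\delta_7}$
stays bounded.

Choose suitable representatives $z_i\in\C^3$. By lemma \ref{t3.3}, for
$\epsilon\to0$ the functional $\epsilon\,\ell_\gamma$ on forms of
bidegree $(3,3)$ in $(x,y)$ tends to a nonzero multiple of
\begin{equation}\label{6.3}
\ell_0(h):=\sum_{i,j\leq6}T_{ij}\,h(z_i,z_j).
\end{equation}

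\medskip
{\bf The dimension of $A_\gamma$.}
Let $S_{kl}$ be the space of forms of bidegree $(k,l)$. The algebra
$A_\gamma$ is bigraded. The dimension $a_{kl}$ of its piece of bidegree
$(k,l)$ is the rank of the pairing
$S_{kl}\times S_{3-k,3-l}\to\C$ given by $\ell_\gamma$. So
$a_{kl}=a_{3-k,3-l}=a_{lk}$. For small $\epsilon$, this rank is at least
the rank of the pairing given by $\ell_0$.

\smallskip
(i) Let $k\leq3$. By \eqref{6.2} and the invertibility of $T$, a form
$h\in S_{k0}$ lies in $\aaa_\gamma$ if and only if
$h\cdot(Q_g)_{3-k}=0$. The socle of $Q_g$ has degree 6, so this means
$h\in J_g$. Thus $a_{k0}=1,3,6,7$ for $k=0,1,2,3$.

\smallskip
(ii) A conic through $z_1,\dots,z_6$ would contain all four lines. So
quadratic forms take arbitrary values at these six points. An element of
$S_{11}$ in the kernel for $\ell_0$ therefore vanishes at all
$(z_i,z_j)$ with $i,j\leq4$, and is zero. Thus $a_{11}=9$.

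\smallskip
(iii) By evaluating the quadratic factor at the six points, identify
$S_{21}$ with 6-tuples $(b_i)$ of linear forms, and $S_{12}$ with
6-tuples $(b_j')$. The pairing given by \eqref{6.3} becomes
$$\sum_{i,j\leq6}T_{ij}\,b_i(z_j)\,b_j'(z_i).$$
It is the direct sum of two blocks. The block with $i,j\in\{5,6\}$ has
rank 4, since $z_5$ and $z_6$ are linearly independent.

We claim that the block with $i,j\leq4$ has the full rank 12. No three
of $z_1,\dots,z_4$ are collinear. So up to a factor they satisfy a unique
relation $\sum\lambda_iz_i=0$, and all $\lambda_i\neq0$. If
$(b_1,\dots,b_4)$ is in the kernel, then
$T_{ij}b_i(z_j)=\lambda_i\nu_j$ for some numbers $\nu_j$. As
$T_{ij}=\pm1$,
$$0=\sum_j\lambda_jb_i(z_j)=\lambda_i\sum_jT_{ij}\lambda_j\nu_j
\qquad(i=1,\dots,4).$$
The block of $T$ is invertible, so all $\nu_j$ and all $b_i$ vanish.
Thus $a_{21}\geq16$.

\smallskip
Together, (i)--(iii) give the entrywise bound
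$$(a_{kl})_{0\leq k,l\leq3}\geq
\begin{pmatrix}1&3&6&7\\3&9&16&6\\6&16&9&3\\7&6&3&1\end{pmatrix}.$$
The entries add up to 102.
\hfill$\Box$

\end{document}
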